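\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LL}{\mathrm{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\TC}{TC}

\begin{document}

\title{Chip-firing and the free group action defined by $1+a+b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer three questions of Lind and Schmidt by showing that the algebraic
action of the free group defined by $1+a+b$ is mixing, has completely positive
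entropy for every sofic approximation, and is neither a Bernoulli shift nor a
factor of one.
\end{abstract}

\maketitle

\section{Introduction}

An element $f=\sum f_s s$ of the integer group ring of a countable group
$\Gamma$ determines a compact abelian group
\[
X_f=\Big\{x\in\T^\Gamma \,\Big|\, \sum_s f_s x_{gs}=0 \text{ for all } g\Big\},
\qquad \T=\R/\Z .
\]
The shift action of $\Gamma$ on $X_f$ preserves Haar measure and is called a
\emph{principal algebraic action}. One can regard $X_f$ as the critical group of
an infinite integer matrix. A basic problem is to decide when the action is
isomorphic to a Bernoulli shift.

For $\Gamma=\Z^d$ the theory is complete. Rudolph and Schmidt~\cite{RS} proved
that an algebraic action is Bernoulli as soon as it has \emph{completely positive
entropy}, meaning that every non-trivial factor has positive entropy. The
standard example is $f=1+a+b$, with $a,b$ the generators of $\Z^2$.

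For the free group on $a,b$, Lind and Schmidt~\cite{LS} proved that $3-a-b$
gives a Bernoulli shift. Hayes~\cite{HayesHarm} and Li and Liu~\cite{LiLiu}
found many more Bernoulli factors and Bernoulli shifts. In these examples one
coefficient of $f$ dominates the others. Lind and Schmidt close their paper
with the non-commutative $1+a+b$, where no coefficient dominates. They ask
whether this action is mixing, whether it has completely positive entropy for
every sofic approximation, and whether it is Bernoulli.

In this paper we show that the answers are yes, yes and no
(Proposition~\ref{prop:mix}, Theorem~\ref{thm:cpe} and Theorem~\ref{thm:main}).
The same holds for $1+a_1+\dots+a_r$ over the free group of any rank $r\ge2$.
Mixing is easy. Our main result is the third answer, in a strong form:
\emph{every equivariant measurable map from a Bernoulli shift to $X_f$ is almost
surely constant}.

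The closest earlier work is by Austin, Bowen and Shriver~\cite{ABS}. They
construct a non-Bernoulli parity check subshift that has completely positive
entropy for most sofic approximations. Their obstruction is that the finite
models shatter into small clusters. Non-algebraic examples were given
in~\cite{AB}. In our case the group $X_f$ is connected, and its Haar measure is
a weak limit of factors of Bernoulli shifts (Proposition~\ref{prop:weak}). Hence
no obstruction that is closed under weak limits can apply.

We use the language of the chip-firing model of Guzm\'an and Klivans~\cite{GK}.
To chip-fire with an invertible matrix $\LL$ that is not an M-matrix, they run a
parallel system of real configurations governed by an M-matrix. If that matrix
is the identity, chips $c$ correspond to the real vector $Y=\LL^{-1}c$, firing
changes $Y$ by integers, the superstable configurations are those with $Y$ in a
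unit cube, and the energy is $\|Y\|_2^2$. In these terms, we study the difference of two
correlated samples from a supposed Bernoulli factor. As the correlation tends to
one, the least density $\delta$ of chips representing the difference passes
through all small scales. Lowering $\delta$ by a factor $\log^3(1/\delta)$
releases energy at least $c/\log(1/\delta)$. These amounts have a divergent sum,
while the available energy is finite.

Several ingredients are borrowed. Real lifts of points of $X_f$ are a
standard tool, see e.g.~\cite{ES}. Our entropy inequality rests on the counting
argument of Bowen~\cite{Bowen} and on its Gaussian refinement by Backhausz and
Szegedy~\cite{BS}, who used it to show that almost eigenvectors of random regular
graphs are Gaussian. Correlated copies of a local algorithm were used
in~\cite{GS,RV}, nested families of copies in~\cite{HS}, and a related obstruction
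to integer rounding appears in~\cite{GKPX}. The thresholding in
Section~\ref{sec:cpe} is modeled on sparse regression codes~\cite{VST}.

Section~\ref{sec:setup} describes the model. Section~\ref{sec:entropy} proves
the entropy inequality and Section~\ref{sec:super} applies it to superstable
configurations. The main theorem is in Section~\ref{sec:energy}, and completely
positive entropy is in Section~\ref{sec:cpe}. Section~\ref{sec:cases} records
special cases.

\section{Chip-Firing on a Free Group}\label{sec:setup}

Fix $r\ge2$ and put $d=r+1$. Let $\Gamma$ be free on $a_1,\dots,a_r$, and let
$a_0$ be the identity. Define
\[
(\LL Y)_g=\sum_{i=0}^r Y_{ga_i},\qquad X=\{x\in\T^\Gamma \mid \LL x=0\}.
\]
The group acts by $(hx)_g=x_{h^{-1}g}$, and $\mu$ is Haar measure on $X$. We
abbreviate the subscript $a_i$ to $i$, so $(\LL Y)_0=Y_0+\dots+Y_r$. The letters
$c,C$ denote positive constants depending only on $r$.

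Take two copies of $\Gamma$, called \emph{sites} and \emph{nodes}, and join the
node $g$ to the sites $ga_0,\dots,ga_r$. The result is the $d$-regular tree, and
$\LL$ is its node-by-site adjacency matrix.

\begin{definition}
A configuration $Y\in\R^\Gamma$ is \emph{valid} if its vector of \emph{chips}
$\LL Y$ is integral. Valid configurations $Y,Y'$ are \emph{equivalent} if
$Y-Y'\in\Z^\Gamma$. A valid configuration is \emph{superstable} if it lies in
$[-\frac12,\frac12)^\Gamma$.
\end{definition}

This is the pairing $(\LL,\mathrm I)$ of~\cite{GK}, with the unit cube centered
and the sign condition dropped. The equivalence classes are the points of $X$.
Each class contains exactly one superstable configuration.

\begin{example}\label{ex:chip}
Put the value $\frac1d(-1/r)^k$ on all sites at distance $2k+1$ from a fixed
node. This configuration is superstable and has a single chip. There are
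$dr^{2k}$ such sites, so every $k$ contributes $1/d$ to $\|Y\|_2^2$. Thus the
energy is infinite, and it is spread evenly over all distances.
\end{example}

\begin{definition}
A \emph{factor field} is a random element of $\R^\Gamma$ or $\T^\Gamma$ that is
an equivariant measurable function of independent, identically distributed
labels $(\omega_g)_{g\in\Gamma}$. It is \emph{local} if $Y_0$ depends on finitely
many labels. A real factor field has \emph{energy} $\E Y_0^2$ and \emph{weight}
$\E|(\LL Y)_0|$.
\end{definition}

Labels take values in any standard probability space, so independent labels can
always be added. Every factor field is a limit in probability of local ones.

We need the following standard facts about the tree, see~\cite{FN}. The spectral
measure $\nu$ of its adjacency operator has density
$d\sqrt{4r-\lambda^2}/(2\pi(d^2-\lambda^2))$. This density is bounded, and it is
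continuous and positive at $0$. In particular $\LL$ is injective on
$\ell^2(\Gamma)$. The spectral measure between two vertices at distance $j$ is
$\phi_\lambda(j)\,d\nu$, where $\phi_\lambda(j)$ is a polynomial in $\lambda$ and
\begin{equation}\label{eq:sph}
|\phi_\lambda(j)|\le(1+j)r^{-j/2}\ \text{ on the support of }\nu,
\qquad \phi_0(2k)=(-1/r)^k .
\end{equation}
Put $\Psi(s)=\frac12\int\log(\lambda^2+s^2)\,d\nu$. The resolvent formula gives
$\Psi'(s)=1/(s+d\gamma)$, where $\gamma>0$ solves $s=1/\gamma-r\gamma$.
Integrating from $s=\infty$ gives
$\Psi=-\log\gamma-\frac{r-1}2\log(1+\gamma^2)$. Hence, as in~\cite{BA},
\begin{equation}\label{eq:det}
\Psi(0)=\tfrac r2\log r-\tfrac{r-1}2\log d .
\end{equation}

Solutions of $\LL x=0$ can be built outward from a root site. At each node one
value is already known, $r-1$ of the others are free, and the last is determined.
In the same way, $\LL$ maps $\T^\Gamma$ onto $\T^\Gamma$.

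The \emph{Gaussian wave} $W^\circ$ is the real solution built as follows. The
root value is standard normal. At a node with known value $w$, the other $r$
values are $-w/r$ plus an independent isotropic Gaussian vector in the sum-zero
hyperplane, scaled so that all values have variance one. The covariance of
$W^\circ$ is $\phi_0$. The free values have positive densities, so $W^\circ$
modulo $1$ has full support in $X$.

\begin{proposition}\label{prop:mix}
The action on $(X,\mu)$ is mixing.
\end{proposition}
\begin{proof}
Deleting a node leaves $d\ge3$ branches. Any solutions on two of the branches
extend to a point of $X$, since the root of a third branch can be given any
value. A surjective homomorphism preserves Haar measure, so the restrictions of
$x$ to two branches are independent. If $F\subset\Gamma$ is finite and $g$ is a
long word, then $F$ and $gF$ lie in different branches at some node.
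\end{proof}

The next statement is known when $f$ has a square-summable
inverse~\cite{HayesWeak}. Our $f$ has none.

\begin{proposition}\label{prop:weak}
The measure $\mu$ is a weak limit of laws of local factor fields.
\end{proposition}
\begin{proof}
Let $u$ be uniform on $\T^\Gamma$. Then $\LL u$ is uniform, so its representative
$b\in[-\frac12,\frac12)^\Gamma$ has independent centered coordinates. Put
$x^s=u-\LL^*(\LL\LL^*+s^2)^{-1}b$ modulo $1$, with the sums converging in mean
square. Adding a point of $X$ to $u$ does not change $b$, so the law of $x^s$ is
invariant under translation by $X$. Moreover $\LL x^s$ is the reduction of
$s^2(\LL\LL^*+s^2)^{-1}b$, which tends to $0$ in mean square as $s\to0$. Every
limit law is therefore $X$-invariant and supported on $X$, so it equals $\mu$.
\end{proof}

Finally we fix language for finite models. Let $\Gamma$ act on the right on sets
$V$ of size $n\to\infty$, with each $g\neq a_0$ fixing $o(n)$ points. The matrix
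$\LL$ and the rule of any local factor field make sense on $V$. The
\emph{empirical law} of a vector $z$ is the law of $(z_{vg})_{g\in\Gamma}$ for
uniform $v\in V$. We use two routine facts.
\begin{itemize}
\item[(F1)] Apply a local rule to independent labels on $V$. By Chebyshev's
inequality, the empirical law of the result converges in probability to the law
of the field. Its joint empirical law with any vector independent of the labels
is asymptotically a product.
\item[(F2)] The singular values of $\LL$ on $V$ are asymptotically distributed as
$|\lambda|$ under $\nu$. Since $\nu$ has no atoms, bounded piecewise continuous
functions of $\LL^T\LL$ or $\LL\LL^T$ are approximated by polynomials in the
normalized Hilbert--Schmidt norm. Thus (F1) also applies to Gaussian vectors
defined by such functions.
\end{itemize}

\section{Entropy Inequalities}\label{sec:entropy}

We write $H$ for Shannon entropy, $h$ for differential entropy and $I$ for mutual
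information. The first lemma is a version of the inequality of Backhausz and
Szegedy~\cite{BS}. We include a proof.

\begin{lemma}\label{lem:count}
Let $Y$ be a bounded real factor field, and let $\tau,s>0$. Let $W$ be an
independent centered Gaussian field with covariance
$\tau^2(\LL^*\LL+s^2)^{-1}$, and put $U=Y+W$. Then
\[
h(U_0,\dots,U_r)-r\,h(U_0)\ge\tfrac12\log(2\pi e\tau^2)-\Psi(s).
\]
\end{lemma}
\begin{proof}
Let $\TC$ denote the relative entropy of a joint law with respect to the product
of its marginals. The claim reads
\begin{equation}\label{eq:tc}
\TC(U_0,\dots,U_r)\le h(U_0)-\tfrac12\log(2\pi e\tau^2)+\Psi(s).
\end{equation}
Under convergence in law together with second moments, $\TC$ is lower
semicontinuous and $h$ is upper semicontinuous. So we may assume $Y$ is local.

Let the generators act on $n$ points by a tuple $\sigma$ of independent uniform
permutations. With probability tending to one there are few short cycles, so
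(F1) and (F2) apply. Form $U^n=Y^n+W^n\in\R^n$ by the same formulas. Its
coordinates are identically distributed, so for any point $v$,
\[
I(U^n;\sigma)=h(U^n)-h(U^n\mid\sigma)\le n\,h(U^n_v)-h(W^n\mid\sigma).
\]
Here $h(W^n\mid\sigma)=\frac n2\log(2\pi e\tau^2)-\frac12\E\log\det(\LL^T\LL+s^2)$.
Hence $\limsup I(U^n;\sigma)/n$ is at most the right side of~\eqref{eq:tc}.

Now partition $\R$ into finitely many intervals and color each $v$ by the
interval containing $U^n_v$. Let $Q$ be the empirical distribution of the color
pattern of $(va_0,\dots,va_r)$. It takes polynomially many values. Fix a
coloring, with color frequencies $P$. By Stirling's formula, the proportion of
all $\sigma$ that produce a given attainable $Q$ is
\[
\exp\big(n(H(Q)-d\,H(P))+O(\log n)\big)=\exp\big(-n\TC(Q)+O(\log n)\big).
\]
Therefore $I(U^n;\sigma)\ge n\,\E\TC(Q)-O(\log n)$. The distribution $Q$ converges
in probability to the law of the colors of $(U_0,\dots,U_r)$. Refining the
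partition gives~\eqref{eq:tc}.
\end{proof}

We combine this with the entropy form of the geometric Brascamp--Lieb
inequality~\cite{CC}. It says that if unit vectors $u_i\in\R^d$ and weights
$c_i>0$ satisfy $\sum c_iu_iu_i^T=\mathrm I$, then
$h(Z)\le\sum c_i\,h(u_i\cdot Z)$ for every random vector $Z$ with finite entropy
and finite second moment. The constant it produces cancels~\eqref{eq:det}
exactly.

\begin{theorem}\label{thm:info}
Let $Y$ be a bounded real factor field. Let $\ell$ be a finite-valued function of
the labels that determines $(\LL Y)_0$. Then
\[
\frac rd\sum_{i=0}^r I(Y_i;\ell)\le H(\ell).
\]
\end{theorem}
\begin{proof}
Let $U$ be as in Lemma~\ref{lem:count}, and let a bar denote the average over
$i=0,\dots,r$. Use the vectors $\sqrt{d/r}\,(e_i-\one/d)$ with weight $r/d$ and
the vector $\one/\sqrt d$ with weight $1$. Conditionally on $\ell$ we get
\[
h(U_0,\dots,U_r\mid\ell)\le\frac rd\sum_i h(U_i-\bar U\mid\ell)
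+h\big((\LL U)_0\mid\ell\big)+\frac r2\log\frac dr-\frac12\log d .
\]
The last two terms add up to $-\Psi(0)$.

Given $\ell$, the average $\bar Y$ is constant. The variance of $(\LL W)_0$ is at
most $\tau^2$, so $h((\LL U)_0\mid\ell)\le\frac12\log(2\pi e\tau^2)$. By the
symmetry of the tree, $W_0,\dots,W_r$ are exchangeable. Thus $W_i-\bar W$ is a
Gaussian variable, independent of $(Y,\ell)$, with smaller variance than $W_i$.
It follows that $h(U_i-\bar U\mid\ell)\le h(U_i\mid\ell)$.

Removing the conditioning on the left costs at most $H(\ell)$.
Lemma~\ref{lem:count} now gives
\[
\frac rd\sum_i I(U_i;\ell)\le H(\ell)+\Psi(s)-\Psi(0).
\]
Let $\tau\to0$, using lower semicontinuity of $I$, and then let $s\to0$.
\end{proof}

It follows that a field with few chips has Gaussian tails, up to a small error.

\begin{lemma}\label{lem:tail}
There is $p_0>0$, depending only on $r$, with the following property. Let $Y$ be
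a bounded real factor field such that $(\LL Y)_0$ is finite-valued, and suppose
that $H((\LL Y)_0)\le\beta$ and $\PP((\LL Y)_0\ne0)\le\beta$. If
$\PP(|Y_0|\ge\varepsilon)\le p_0$, then for all integers $n\ge1$,
\[
\PP(|Y_0|\ge n\varepsilon)\le\max\{e^{-n^2},\,4n^r\beta\}.
\]
\end{lemma}
\begin{proof}
Rescale so that $\varepsilon=1$, and write
$\alpha(j)=\PP(|Y_0|\ge j)=e^{-\Lambda(j)}$. Let $q$ be the probability of the
event $A=\{|Y_i|\ge j_i\text{ for }0\le i\le r\}$. Then
$I(Y_i;\one_A)\ge q\Lambda(j_i)$. Theorem~\ref{thm:info}, with
$\ell=(\one_A,(\LL Y)_0)$, gives
$\frac rd\,q\sum\Lambda(j_i)\le q\log(e/q)+\beta$. Therefore
\begin{equation}\label{eq:box}
q\le\max\Big\{\beta,\ e^2\prod_{i=0}^r\alpha(j_i)^{r/d}\Big\}.
\end{equation}

Let $n>r$. If $|Y_0|\ge n$ and $(\LL Y)_0=0$, there are integers
$0\le j_i\le|Y_i|$ with $j_1+\dots+j_r=n-r$. There are at most $n^r$ such tuples.
So by~\eqref{eq:box},
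\[
\alpha(n)\le2n^r\beta+e^2n^r\alpha(n)^{r/d}\max\prod_{i=1}^r\alpha(j_i)^{r/d}.
\]
If $\alpha(n)>4n^r\beta$, this rearranges to
\begin{equation}\label{eq:rec}
\Lambda(n)\ge r\min\sum_{i=1}^r\Lambda(j_i)-d\log(2e^2n^r).
\end{equation}

Choose $n_0$ so that $n-4r^2\ge d\log(2e^2n^r)$ for $n\ge n_0$, and put
$p_0=\exp(-n_0^2-5n_0)$. We claim that $\alpha(n)>4n^r\beta$ implies
$\Lambda(n)\ge n^2+5n$. This is clear for $0\le n\le n_0$. The hypothesis passes
from $n$ to all smaller values. So for $n>n_0$, induction and Cauchy--Schwarz
bound the first term of~\eqref{eq:rec} below by
\[
(n-r)^2+5r(n-r)=n^2+3rn-4r^2\ge n^2+5n+(n-4r^2).
\]
This proves the claim and the lemma.
\end{proof}

To apply Lemma~\ref{lem:tail} we use the increasing function
$\Phi(\gamma)=\gamma(\log(1/\gamma)+3)$ on $(0,1]$. An integer random variable
$J$ with $\E|J|\le\gamma$ has $H(J)\le\Phi(\gamma)$. This follows by comparing
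its law with the law proportional to $(\gamma/2)^{|j|}$.

\section{Superstability}\label{sec:super}

In a superstable configuration, a chip cannot be produced by one site alone. This
forces a superstable factor field with chips of density $q$ to have energy at
least $c/\log(e/q)$. We need a version that allows a few fractional chips.

\begin{proposition}\label{prop:cost}
There is $p>0$, depending only on $r$, with the following property. Let $U$ and
$\rho$ be bounded real factor fields on the same labels, with $|U_0|\le\frac12$.
Suppose that $\LL U-\rho$ and $N\rho$ are integral for some integer $N\ge1$, and
that
\[
q:=\PP\big(\rho_0=0,\ (\LL U)_0\neq0\big)>0,\qquad \E|N\rho_0|\le q/100 .
\]
Then
\[
\PP\Big(|U_0|\ge\frac1{4r\sqrt{\log(e/q)}}\Big)\ge p .
\]
\end{proposition}
\begin{proof}
Let $A$ be the event defining $q$, and let $\ell=(\rho_0,(\LL U)_0)$. Given
$\rho_0$, the variable $(\LL U)_0$ takes at most $d+1$ values. It vanishes off
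$A\cup\{\rho_0\ne0\}$. Hence
\[
H(\ell)\le\Phi(q/100)+q\log(e/q)+1.01\,q\log(d+1)\le q\big(1.01\log(1/q)+C\big).
\]

On $A$ we have $|U_0+\dots+U_r|\ge1$, while every term is at most $\frac12$ in
absolute value. So at least two terms satisfy $|U_i|\ge1/(2r)$. Put
$\alpha=\PP(|U_0|\ge1/(2r))$ and $\pi_i=\PP(|U_i|\ge1/(2r)\mid A)$. Then
$\sum\pi_i\ge2$, and in particular $d\alpha\ge2q$. Since $\ell$ determines $A$,
\[
I(U_i;\ell)\ge q\big(\pi_i\log(1/\alpha)-\log2\big).
\]
As $2r/d\ge4/3$, Theorem~\ref{thm:info} gives
$\frac43\log(1/\alpha)\le1.01\log(1/q)+C$. Thus $\alpha\ge cq^{0.76}$.

Put $n=\lceil\sqrt{\log(e/q)}\,\rceil$ and suppose that
$\PP(|U_0|\ge1/(2rn))\le p_0$. Lemma~\ref{lem:tail}, with $\beta=Cq\log(e/q)$,
gives $\alpha\le Cq\log^{1+r/2}(e/q)$. This contradicts $\alpha\ge cq^{0.76}$
when $q$ is below a constant $q_0$. For $q\ge q_0$ we have $\alpha\ge2q_0/d$.
So $p=\min\{p_0,2q_0/d\}$ works.
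\end{proof}

\section{Energy Divergence}\label{sec:energy}

The sum of two superstable configurations need not be superstable. We therefore
work with a more flexible class of representatives. Put $p_1=p_0/4$. Choose an
integer $n_1\ge1$ and a number $\delta_*\in(0,1]$ with $e^{-n_1^2}\le p_1/2$ and
$4n_1^r\Phi(\delta_*)\le p_1/2$. Put $\varepsilon_*=1/(8n_1)$.

\begin{definition}
A bounded valid factor field $Y$ is \emph{small} if
$\PP(|Y_0|\ge\varepsilon_*)\le p_1$. It is \emph{moderate} if
$\PP(|Y_0|\ge4\varepsilon_*)\le p_0$.
\end{definition}
Note that a signed sum of at most four small fields is moderate.

\begin{lemma}\label{lem:mod}
Let $Y$ be moderate, of weight at most $\gamma\in(0,1]$, and let $n\ge1$.
\begin{itemize}
\item[(a)] $\PP(|Y_0|\ge n)\le e^{-n^2}+4n^r\Phi(\gamma)$.
\item[(b)] If $Y$ is integral, then $\PP(Y_0\ne0)\le e^{-n^2}+4n^r\Phi(\gamma)$.
\item[(c)] If $\gamma\le\delta_*$ and
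$\PP(\operatorname{dist}(Y_0,\Z)\ge\varepsilon_*)\le p_1/2$, then $Y$ is small.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:tail} with $\beta=\Phi(\gamma)$. Take $\varepsilon=1$ for
(a) and $\varepsilon=1/n$ for (b). For (c), take $\varepsilon=4\varepsilon_*$ and
$n=n_1$, which gives $\PP(|Y_0|\ge\frac12)\le p_1/2$.
\end{proof}

Suppose now that $x=x(\omega)$ is a factor field with values in $X$ that is not
almost surely constant. We may take the labels to be standard normal.

\begin{definition}
A \emph{$t$-pair} consists of two families $\omega,\omega'$ of standard normal
labels such that the vectors $(\omega_g,\omega'_g)$ are independent and Gaussian
with correlation $e^{-t}$. A \emph{$t$-lift} is a bounded valid factor field that
reduces modulo $1$ to $x(\omega')-x(\omega)$. It may depend on further labels.
Let $\delta(t)$ be the infimum of the weights of small $t$-lifts.
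\end{definition}

The further labels can be sampled site by site given $(\omega_g,\omega'_g)$. So a
$t$-lift can be reproduced, with the same law, on any other $t$-pair.

As $t\to0$, the difference $x(\omega')-x(\omega)$ tends to $0$ in probability.
Hence the superstable $t$-lift tends to $0$ in probability, and its weight tends
to $0$. Fix $t_*>0$ so that for $t\le t_*$ this lift has weight at most
$\delta_*$ and satisfies $\PP(|Y_0|\ge\varepsilon_*)\le p_1/2$. Then
$\delta(t)\le\delta_*$ for $t\le t_*$, and $\delta(t)\to0$ as $t\to0$.

\begin{lemma}\label{lem:delta}
Let $0<t\le t_*$.
\begin{itemize}
\item[(a)] Every moderate $t$-lift has weight at least $\delta(t)$.
\item[(b)] $\delta(t/2)\ge\delta(t)/2$.
\item[(c)] $\delta(t)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Either the weight exceeds $\delta_*$, or the lift is small by
Lemma~\ref{lem:mod}(c).

(b) Take a Markov chain $\omega,\omega',\omega''$ whose two steps are
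$(t/2)$-pairs. The sum of small lifts for the two steps is a moderate $t$-lift.
Now apply (a).

(c) Suppose not. Choose small $t$-lifts $Y^i$ on one $t$-pair with weights at
most $e^{-i}$. Apply Lemma~\ref{lem:mod}(b) with $n=i$ to $Y^{i+1}-Y^i$. By
Borel--Cantelli, each coordinate of $Y^i$ is eventually constant. The limit $Y$
is a factor field with $\LL Y=0$, and Lemma~\ref{lem:mod}(a) gives
$\PP(|Y_0|\ge n)\le e^{-n^2}$.

Thus $Y_0$ is a square-integrable function of the labels that is killed by
$a_0+\dots+a_r$. The representation of $\Gamma$ on such functions is the sum of
the constants and copies of the regular representation. The element
$a_0+\dots+a_r$ is injective on each summand, so $Y=0$. Hence
$x(\omega)=x(\omega')$ almost surely. Every bounded function of $x$ is then fixed
by the Ornstein--Uhlenbeck operator at time $t$, and so is constant. This
contradicts the choice of $x$.
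\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Every factor field with values in $X$ is almost surely constant. In particular,
$(X,\mu)$ is not a factor of a Bernoulli shift.
\end{theorem}
\begin{proof}
Suppose that $x$ is a non-constant field as above.

\emph{Scales.} By Lemma~\ref{lem:delta}, repeated halving of $t$ produces times
$t_1>t_2>\cdots$ such that $\delta_j=\delta(t_j)$ and
$k_j=\lceil\log(1/\delta_j)\rceil\ge2$ satisfy
\[
\frac{\delta_j}{2k_j^3}\le\delta_{j+1}\le\frac{\delta_j}{k_j^3}.
\]
Then $k_j\to\infty$ and $k_j\le k_{j+1}\le k_j+3\log k_j+2$. So $k_j=O(j\log j)$
and
\begin{equation}\label{eq:div}
\sum_j 1/k_j=\infty .
\end{equation}
Choose a small $t_j$-lift $Y^j$ of weight at most $2\delta_j$. Its truncated
energy
\[
v_j=\E\min\{(Y^j_0)^2,k_j^2\}
\]
is bounded uniformly in $j$, by Lemma~\ref{lem:mod}(a). We will show that
\begin{equation}\label{eq:drop}
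v_j-v_{j+1}\ge c/k_j\quad\text{for all large }j.
\end{equation}
Since $v_j\ge0$, this contradicts~\eqref{eq:div}.

\emph{Two clusters.} Fix a large $j$, and put $k=k_j$ and $N=k^2$. Take label
families $\omega^1,\dots,\omega^{2N}$, jointly Gaussian at each site, and divide
the indices into the clusters $\{1,\dots,N\}$ and $\{N+1,\dots,2N\}$. Arrange
that two distinct families form a $t_{j+1}$-pair if they are in the same cluster,
and a $t_j$-pair otherwise. For $i<l$, reproduce $Y^{j+1}$ or $Y^j$,
respectively, on the pair $(\omega^i,\omega^l)$, and call the result $Y^{il}$.
Define
\[
Z^1=0,\qquad Z^l=Y^{1l}\ \ (1<l\le N+1),\qquad
Z^l=Z^{N+1}+Y^{N+1,l}\ \ (l>N+1).
\]
Then $Z^l-Z^i-Y^{il}$ is integral and moderate, of weight at most $8\delta_j$.
Let $G$ be the event that $Z^l_0-Z^i_0=Y^{il}_0$ and $|Y^{il}_0|<k$ for all
$i<l$. Parts (a) and (b) of Lemma~\ref{lem:mod}, with $n=k$, give
\[
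\PP(G^c)\le CN^2\big(e^{-k^2}+k^{r+1}\delta_j\big)\le e^{-k/2}.
\]

Let $D=\frac1N\sum_{l>N}Z^l-\frac1N\sum_{i\le N}Z^i$ be the difference of the two
cluster means. We have the identity
\[
N^2D_0^2=\sum_{i\le N<l}(Z^l_0-Z^i_0)^2
-\sum_{\substack{i<l\\ \text{same cluster}}}(Z^l_0-Z^i_0)^2 .
\]
The first sum has $N^2$ terms and the second has $N(N-1)$. Multiplying by
$\one_G$ and taking expectations gives
\begin{equation}\label{eq:upper}
\E[D_0^2\one_G]\le v_j-\Big(1-\frac1N\Big)v_{j+1}+k_{j+1}^2\PP(G^c)
\le v_j-v_{j+1}+\frac C{k^2}.
\end{equation}

\emph{Stabilization.} Write $D=U+z$, with $U\in[-\frac12,\frac12)^\Gamma$ and $z$
integral. We claim that
\begin{equation}\label{eq:lower}
\PP\big(|D_0|\ge c/\sqrt k\,\big)\ge\min\{p,p_1\}.
\end{equation}
This is clear if $\PP(z_0\ne0)>p_1$. Otherwise $z$ is small, and so $Z^{N+1}-z$
is a moderate $t_j$-lift. Its weight is at least $\delta_j$ by
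Lemma~\ref{lem:delta}(a).

Put $\rho=\LL(D-Z^{N+1})$. The field $N(D-Z^{N+1})$ is a signed sum of $2N-2$
copies of $Y^{j+1}$. So $N\rho$ is integral and
\[
\E|N\rho_0|\le4N\delta_{j+1}\le4\delta_j/k .
\]
Also $\LL U-\rho=\LL(Z^{N+1}-z)$ is integral. With $q$ as in
Proposition~\ref{prop:cost}, the bound $|(\LL U)_0|\le d/2$ gives
\[
\delta_j\le\E|(\LL U)_0|+\E|\rho_0|
\le\frac d2\,q+\Big(\frac d2+1\Big)\frac{4\delta_j}k .
\]
For large $k$ it follows that $q\ge\delta_j/d$. Hence $\E|N\rho_0|\le q/100$ and
$\log(e/q)\le2k$. Since $|D_0|\ge|U_0|$, Proposition~\ref{prop:cost}
proves~\eqref{eq:lower}.

By~\eqref{eq:lower} and the bound on $\PP(G^c)$, we have
$\E[D_0^2\one_G]\ge c/k$. Together with~\eqref{eq:upper} this
proves~\eqref{eq:drop}.
\end{proof}

\section{Completely Positive Entropy}\label{sec:cpe}

Factors of Bernoulli shifts have completely positive entropy~\cite{KerrCPE}. We
now show that $(X,\mu)$ has this property too. Since $\Gamma$ is free, any sofic
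approximation can be replaced, without changing entropies, by a sequence of
actions on sets $V$ as in Section~\ref{sec:setup}. The norms $\|\cdot\|_1$ and
$\|\cdot\|_2$ on $\R^V$ are taken with respect to the uniform probability
measure. Inner products and unit vectors are Euclidean.

\begin{definition}
Let $B\subset X$ be a Borel set, and let $\mathcal O$ be a weak neighborhood of
the law of $(x_g,\one_B(g^{-1}x))_{g\in\Gamma}$ under $\mu$. Let
$M_n(\mathcal O)$ count the words $b\in\{0,1\}^V$ such that $(z,b)$ has empirical
law in $\mathcal O$ for some $z\in\T^V$. Put
\[
\operatorname{ent}(B)=\inf_{\mathcal O}\limsup_n\tfrac1n\log M_n(\mathcal O).
\]
\end{definition}
Every factor in which $B$ is measurable has sofic entropy at least
$\operatorname{ent}(B)$, see~\cite{KerrPart}.

We use Talagrand's transport inequality~\cite{Tal} in conditional form. Let
$W\in\R^V$ be Gaussian with covariance at most $\theta\,\mathrm I$, and let $Z$ be
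any random variable. Then one can construct a copy $W'$ of $W$, independent of
$Z$, such that
\begin{equation}\label{eq:tal}
\E\|W-W'\|_2^2\le2\theta\,I(W;Z)/n .
\end{equation}

The next lemma approximates a Gaussian wave by a nearly valid configuration, up
to a correction $z$ that carries little information.

\begin{lemma}\label{lem:wave}
There is a function $\epsilon(\eta)\to0$ as $\eta\to0$ such that the following
holds. For all small $\eta>0$ and all sufficiently small $\eta_0>0$, there are
random vectors $W,\zeta,z\in\R^V$ with these properties for large $n$.
\begin{itemize}
\item[(a)] $W$ is centered Gaussian with covariance at most $(C/\eta)\mathrm I$.
Its empirical law converges in probability to that of a field $W^\eta$, and
$W^\eta\to W^\circ/\sqrt2$ in law as $\eta\to0$.
\item[(b)] $\E\|\LL\zeta-m\|_2^2\le C\eta_0$ for some random $m\in\Z^V$.
\item[(c)] $\E\|\zeta-W-z\|_2^2\le\epsilon(\eta)$ and
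$I(W;z)\le\epsilon(\eta)\,\eta n$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\LL=\sum s_ju_jv_j^T$ be a singular value decomposition on $V$. Let
$g_j,g'_j$ be independent standard normal variables. Put
$\nu_\eta=\nu(\eta\le|\lambda|\le2\eta)\ge c\eta$, and define
\[
w=\nu_\eta^{-1/2}\sum_{\eta\le s_j\le2\eta}g_ju_j,\qquad
W=\nu_\eta^{-1/2}\sum_{\eta\le s_j\le2\eta}\frac\eta{s_j}\,g_jv_j .
\]
The covariance of $W^\eta$ is the $\nu$-average of
$(\eta/\lambda)^2\phi_\lambda$ over $\eta\le|\lambda|\le2\eta$. It tends to
$\phi_0/2$, which proves (a).

Let $g$ be standard normal. Define $T$ by $\E[|g|\one_{|g|>T}]=\eta$, and put
$\delta=\PP(|g|>T)$. Then $\delta/\eta\le1/T\to0$ as $\eta\to0$. Place chips
\[
m_v=\operatorname{sign}(w_v)\one_{|w_v|>T},\qquad\text{and write } m=\eta w+\xi .
\]
On the tree, $w$ has variance one and its correlations $R$ obey the bound
in~\eqref{eq:sph}. As a function of $w_v$, the variable $\xi_v$ is odd,
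orthogonal to $w_v$, and of variance at most $\delta$. Its Hermite expansion
starts in degree three, so the covariances of $\xi$ are at most $\delta|R|^3$ in
absolute value. Since $\sum_j r^j(1+j)^3r^{-3j/2}<\infty$, the covariance
operator of $\xi$ on the tree has norm at most $C\delta$.

Back on $V$, put $\sigma_j^2=\E\langle\xi,u_j\rangle^2$. By (F1) and (F2), the
measures with mass $\sigma_j^2/n$ at $s_j^2$ converge in moments to the spectral
measure of $\xi$ for $\LL\LL^*$ on the tree. Hence for bounded piecewise
continuous $F\ge0$,
\begin{equation}\label{eq:flat}
\limsup_n\frac1n\sum_jF(s_j)\sigma_j^2\le C\delta\int F(|\lambda|)\,d\nu .
\end{equation}

Put $\eta_1=\sqrt{\delta\eta}<\eta$. For $\eta_0<\eta_1$, define
\[
\zeta=\sum_{s_j\ge\eta_0}\frac{\langle m,u_j\rangle}{s_j}\,v_j,\qquad
z=\sum_{\eta_0\le s_j<\eta_1}
\Big(\frac{\langle\xi,u_j\rangle}{s_j}+\frac{g'_j}{\sqrt\eta}\Big)v_j .
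\]
The vector $m-\LL\zeta$ is the part of $\xi$ with $s_j<\eta_0$, so (b) follows
from~\eqref{eq:flat}. In the same way,
\[
\E\|\zeta-W-z\|_2^2\le C(\delta/\eta_1+\eta_1/\eta)\le C\sqrt{\delta/\eta}.
\]
Finally, the Gaussian channel bound and the inequality
$\log(1+AB)\le A+\log(1+B)$ give
\[
I(W;z)\le\frac12\sum_{\eta_0\le s_j<\eta_1}\log\Big(1+\frac{\eta\sigma_j^2}{s_j^2}\Big)
\le\sum_{\eta_0\le s_j<\eta_1}
\Big(\frac{\sigma_j^2}\delta+\log\Big(1+\frac{\eta_1^2}{s_j^2}\Big)\Big).
\]
For large $n$ this is at most $C\eta_1n$, by~\eqref{eq:flat}, (F2) and
$\int_0^\infty\log(1+\eta_1^2/s^2)\,ds=\pi\eta_1$. Take
$\epsilon(\eta)=C\sqrt{\delta/\eta}$.
\end{proof}

\begin{theorem}\label{thm:cpe}
The action on $(X,\mu)$ has completely positive entropy with respect to every
sofic approximation.
\end{theorem}
\begin{proof}
Suppose that $\operatorname{ent}(B)\le0$. We show that $\mu(B)\in\{0,1\}$. Fix
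$\kappa>0$, and choose a Lipschitz function $\varphi:\T^\Gamma\to[0,1]$ of
finitely many coordinates with $\int|\varphi-\one_B|\,d\mu<\kappa$. For
$y\in\T^V$, let $\varphi[y]$ be the vector with entries $\varphi((y_{vg})_g)$.
The map $y\mapsto\varphi[y]$ is Lipschitz uniformly in $n$.

Fix $\eta$, and choose $\mathcal O$ with
$M_n(\mathcal O)\le\exp(\epsilon(\eta)\eta n)$ for large $n$. Approximating $B$
by a set with null boundary, we find a neighborhood $\mathcal U$ of $\mu$ with the
following property. If $y$ has empirical law in $\mathcal U$, then
$\|\varphi[y]-b\|_1\le2\kappa$ for one of the words $b$ counted by
$M_n(\mathcal O)$.

Take $W,\zeta,z$ from Lemma~\ref{lem:wave}. Independently, generate $u\in\T^V$
by a local rule from Proposition~\ref{prop:weak}. We take limits in this order:
first $n\to\infty$; then $\eta_0\to0$, while the law of the local field tends to
$\mu$; and last $\eta\to0$. The notation $o(1)$ refers to this iterated limit.

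By (F1) and Lemma~\ref{lem:wave}(b), after the first two limits the empirical law
of $u+\zeta$ is that of a Haar point plus an independent point of $X$. This law
is $\mu$. So there is a random word $b$, taking at most $M_n(\mathcal O)$ values,
with $\E\|\varphi[u+\zeta]-b\|_1\le2\kappa+o(1)$. By Lemma~\ref{lem:wave}(c),
\[
\E\|\varphi[u+z+W]-b\|_1\le2\kappa+o(1),\qquad
I(W;u,z,b)\le2\epsilon(\eta)\eta n .
\]
Apply~\eqref{eq:tal} with $\theta=C/\eta$. The first estimate remains true when
$W$ is replaced by a copy independent of $(u,z,b)$. Using two such copies, we get
\[
\E\|\varphi[u+z+W']-\varphi[u+z+W'']\|_1\le4\kappa+o(1).
\]
This expectation involves only the laws of four independent vectors. So we may
take $W',W''$ independent of everything else, and then replace $z$ by $\zeta-W$ at
a cost of $o(1)$.

After the first two limits, $u+\zeta$ becomes a Haar point independent of the
three Gaussian fields. After the last, these fields become independent copies of
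$W^\circ/\sqrt2$, which reduce modulo $1$ to points of $X$. Therefore
$\E|\varphi(x)-\varphi(x+W^\circ)|\le4\kappa$, where $x$ has law $\mu$ and is
independent of $W^\circ$. Hence
\[
\E|\one_B(x)-\one_B(x+W^\circ)|\le6\kappa .
\]
Since $\kappa$ was arbitrary, $W^\circ$ modulo $1$ lies almost surely in the
closed subgroup of translations that preserve $B$ up to null sets. As it has full
support, that subgroup is $X$. Thus $\mu(B)\in\{0,1\}$.
\end{proof}

\section{Special Cases}\label{sec:cases}

\subsection{Rank two}
For $r=2$ we obtain the action of $1+a+b$ considered in~\cite{LS}. By Hayes's
determinant formula~\cite{HayesDet} and~\eqref{eq:det}, its sofic entropy is
$\log(2/\sqrt3)$. It is mixing and has completely positive entropy, as in the
commutative case. Unlike the commutative action, it is not Bernoulli. The
Rudolph--Schmidt theorem therefore fails for principal actions of free groups.

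\subsection{Groups with free subgroups}
Let $\Gamma'$ be a countable group in which $a,b$ generate a free subgroup
$\Gamma$ of rank two. A Bernoulli shift over $\Gamma'$ is also a Bernoulli shift
over $\Gamma$, and restriction of coordinates maps the principal
$\Gamma'$-action of $1+a+b$ onto $(X,\mu)$. By Theorem~\ref{thm:main}, this
$\Gamma'$-action is not a factor of a Bernoulli shift.

\medskip
Over the free group, $3-a-b$ gives a Bernoulli shift while $1+a+b$ does not give
a factor of one. Our proof uses the equality of the coefficients both in
Theorem~\ref{thm:info} and in Proposition~\ref{prop:cost}, and it does not locate
the boundary between the two behaviors.

\begin{question}
For which integers $c_0,\dots,c_r$ is the principal action of
$c_0+c_1a_1+\dots+c_ra_r$ a factor of a Bernoulli shift?
\end{question}

\end{document}
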